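\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\QQQ{{\mathbb Q}}
\newcommand\SSS{{\mathcal S}}
\newcommand\es{\emptyset}
\newcommand\dist{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conditions}[theorem]{Conditions}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}{{\bf Proof.}}{\hfill$\square$\medskip}
\newenvironment{proofof}[1]{\medskip\textbf{Proof of #1.}}{\hfill$\square$\medskip}

\begin{document}

\title{Locally Connected Perfectly Normal Compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, in ZFC, a locally connected continuum which is perfectly
normal and hereditarily separable but not metrizable.
This settles a question of M.~E.~Rudin.
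\end{abstract}

\section{Introduction}
\label{sec-intro}

Throughout, spaces are Hausdorff, and we work in ZFC.
HS and HL abbreviate \emph{hereditarily separable} and
\emph{hereditarily Lindel\"of}; a compactum is HL iff it is perfectly normal.
Our result is:

\begin{theorem}
\label{thm-main}
There is a locally arcwise connected continuum $X$ of weight $\aleph_1$
which is both HS and HL.
\end{theorem}

The double arrow space is a non-metrizable HL compactum, and its cone is
a connected one, but the locally connected examples found so far
have needed extra axioms. A compact connected Suslin line is such an example.
Filippov \cite{Fil} obtained an HS example under CH, and
Hart and Kunen (\cite{HK}, Theorem 5.8) used $\diamondsuit$ to obtain HS examples
which are Aronszajn compacta.
Rudin asked whether $\mathrm{MA} + \neg\mathrm{CH}$ makes every locally connected
HL compactum metrizable. The question was recorded by Nyikos \cite{Ny} in 1982;
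for its place among the problems on perfectly normal compacta, see
\cite{Gr,GrM}. Kunen \cite{Ku} showed that a space of Filippov's type can exist
under $\mathrm{MA} + \neg\mathrm{CH}$. He also showed that PFA refutes spaces
of that type, and left open whether it refutes all
non-metrizable locally connected HL compacta.
By Theorem \ref{thm-main}, no consistent axiom does.

Fremlin (\cite{Fr}, 44Qc; see \cite{HK}, \S3) asked whether it is consistent
that every HL compactum has a finite-to-one map to a metric space.
A classical argument (see \cite{Ma}) shows that $X$ has no such map:

\begin{corollary}
Every continuous map $f$ from $X$ to a metric space has a point inverse
which is not totally disconnected.
\end{corollary}
\begin{proof}
Suppose not, and fix a countable base for $f(X)$. For each basic $U$, the components
of $f^{-1}(U)$ are open, so there are only countably many of them.
Every point $p$ has arbitrarily small open neighborhoods $V$ whose boundary
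misses $f^{-1}\{f(p)\}$. If $U \ni f(p)$ misses $f(\partial V)$, then the component
of $p$ in $f^{-1}(U)$ lies in $V$. So these components form a countable base for $X$.
\end{proof}

Most of the work goes into a non-metrizable HS and HL compactum $K$, obtained from the
Cantor set by $\omega_1$ rounds of replacing points by intervals.
Connected point inverses cannot be avoided in a locally connected example
(see \cite{HK2}). In Section \ref{sec-lc}, we obtain $X$ by attaching
a separable metric space to $K$.

Two ideas come from \cite{HK}. One is to get HS and HL together by showing that
each closed set is determined at a countable stage. The other is
an Aronszajn tree of closed subsets of the Cantor set
(\cite{HK}, Proposition 1.8, which follows an argument of Todor\v cevi\'c
given in \cite{GM}). Where \cite{HK} guesses the closed sets by $\diamondsuit$,
we arrange that every closed set is forced to be large.
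Our use of stationary sets to select values is borrowed from
Todor\v cevi\'c's square bracket partitions \cite{To}.

Here is the plan. Each point $x$ of the Cantor set determines a countable branch
of the tree, and each node $t$ carries three real coordinates:
a \emph{height} $z_t$, a \emph{tag} $d_t$, and a \emph{message} $c_t$.
Along the branch of $x$, there is a choice for these only as long as the heights
form a step function with finitely many steps and no message has appeared.
Off the branch there is no choice at all.
Now let $F \subseteq K$ be closed. We first show that, at club many levels,
a further step may be added to a point of $F$ without leaving $F$.
Two nearby steps force the value of a tag, so $F$ has points with arbitrary tags.
A tag can steer the coordinates which lie off the branch; we use this to
erase the added step and leave a message in its place.
Finally, messages can steer those coordinates to approximate any prescribed point.

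Our $X$ maps onto a dendrite with metrizable point inverses. So, by
Lemma 3.6 of \cite{HK}, it is not an Aronszajn compactum, and we do not
answer Question 1.7 of that paper. Also, $X$ is infinite dimensional,
while the $\diamondsuit$ examples can be made one dimensional.

\begin{question}
Does Theorem \ref{thm-main} hold with $\dim(X) = 1$?
\end{question}

\section{The Tree}
\label{sec-tree}

Fix an Aronszajn tree $T \subseteq 2^{<\omega_1}$, closed under initial segments
and one-step extensions, together with a strictly increasing $q : T \to \QQQ$;
such a $T$ is obtained by coding any special Aronszajn tree.
The level of $t$ is $|t|$, and the immediate successors of $m$ are $m0$ and $m1$.
Intervals such as $(s,t]$ are taken in $T$.
A \emph{branch} is a downward closed chain in $T \setminus \{\es\}$;
it need not be maximal.

List $\QQQ$ as $r_1, r_2, \ldots$, with $r_1 = q(\es)$, and define the
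\emph{index} $k(t)$ by $q(t) = r_{k(t)}$. Then $k$ is 1-1 on chains.
The letter $S$ always denotes a chain of non-root nodes.
If $S$ is finite, $k(S)$ is the largest index in $S$, with $k(\es) = 0$ for
the empty chain.

\begin{notation}
$B$ is the Cantor set $2^\QQQ$. For $t \in T$, let
$D_t = \{r \in \QQQ : \exists s < t \, [r \le q(s)]\}$.
Define $e_t : D_t \to 2$ by $e_t(q(s)) = t(|s|)$ for $s < t$,
and $e_t(r) = 0$ for all other $r$. Let $B_t = \{x \in B : e_t \subseteq x\}$.
Let $n_t(x)$ be the least $n$ such that $r_n \in D_t$ and $x(r_n) \ne e_t(r_n)$,
with $n_t(x) = \infty$ when $x \in B_t$.
\end{notation}

Each $n_t : B \to \omega \cup \{\infty\}$ is continuous, and $s \le t$ implies
$n_s \ge n_t$. Incomparable nodes have disjoint $B_t$, and
$B_t = \bigcap_{s<t} B_s$ at limit nodes. Thus
$b(x) := \{t \ne \es : x \in B_t\}$ is a countable branch.
We write $x|\alpha$ for its node at level $\alpha$, if it has one.

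\begin{notation}
Let $\lambda_t = \sum_{s<t} 2^{-k(s)}$ and $\rho_t = \lambda_t + 2^{-k(t)}$.
Let $h_t : [0,1] \to [0,1]$ be $1$ on $[0,\lambda_t]$, $0$ on $[\rho_t,1]$,
and linear in between.
If $v$ is a limit node, $J_v$ is the set of nodes strictly between $v$ and the
last node below $v$ of index less than $k(v)$; for other $v$, $J_v = \es$.
For $s \in J_v$, let $N(s,v) = \min\{k(u) : s \le u < v\}$, and let $N(v,v) = \infty$.
\end{notation}

Every node of $J_v$ has index greater than $k(v)$. So, for finite $S$,
\[
S \cap (J_v \cup \{v\}) \ne \es \ \Longrightarrow\ k(v) \le k(S) \ . \tag{$*$}
\]
We write $s_l \uparrow s$ when the $s_l$ strictly increase to $s$.
In that case $k(s_l) \to \infty$, $\lambda_{s_l} \to \lambda_s$, and each node lies
in only finitely many $J_{s_l}$. If also $s \in J_v \cup \{v\}$, then
$s_l \in J_v$ for large $l$, and $N(s_l,v) \to N(s,v)$.

A node $m$ \emph{splits} in a subtree $\Sigma$ if $m0, m1 \in \Sigma$.
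Since $T$ has countable levels and no uncountable chains:

\begin{lemma}
\label{lem-sub}
Assume that $|t_\alpha| \ge \alpha$ for $\gamma < \alpha < \omega_1$, and let
$\Sigma$ be the set of nodes which lie below $t_\alpha$ for uncountably many $\alpha$.
Then $\es \in \Sigma$, and above each node of $\Sigma$ there are nodes of
arbitrarily high level which split in $\Sigma$.
\end{lemma}

\section{Legal Patterns}
\label{sec-pat}

This section describes the coordinates which will be allowed along $b(x)$.
A \emph{pattern} on a branch $b$ is a family of pairs
$(z_u, c_u) \in [0,1]^2$, for $u \in b$.

\begin{definition}
For finite $S$, let $A_S = \frac12 \prod_{s \in S} 2^{-k(s)}$.
For $S$ of order type at most $\omega$, let
$a_S = \sum_{s \in S} A_{\{u \in S \,:\, u < s\}}$, and let $P_S$ be the
pattern with $z_u = a_{S \cap (\es,u]}$ and $c_u = 0$.
Such patterns are \emph{plain}, and $P_S$ is \emph{finite} if $S$ is.
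If $S$ is finite, $\xi \in [0,1]$, and $\xi \ge \rho_s$ for all $s \in S$,
then $P_S^\xi$ is obtained from $P_S$ by adding $A_S \, h_u(\xi)$ to each $z_u$.
\end{definition}

So $P_S^1 = P_S$, and $P_S^{\lambda_t} = P_{S \cup \{t\}}$ when $t$ is above $S$.
As $\xi$ varies, a new step of size $A_S$ slides continuously along the branch.

A message will postpone this new step for as long as it predicts the branch correctly.
A \emph{code} is a quadruple $(i,\varepsilon,n,\sigma)$, where
$\varepsilon \in 2$, $\sigma$ maps some $\{1,\ldots,|\sigma|\}$ into $2$,
and $1 \le i,n \le |\sigma|$. List the codes in type $\omega$, and identify each
with its place $j$ in the list. Then $|\sigma_j| \to \infty$.
A node \emph{violates} $j$ if it is $me$, where $e \in 2$,
$k(m) \le |\sigma_j|$, and $e \ne \sigma_j(k(m))$.

Fix disjoint closed intervals $I_j \subset (0,1)$ converging to $0$,
and non-degenerate closed intervals $I'_j$ interior to them.
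Fix a continuous $\eta : (0,1] \to [0,1]$ which is $1$ on each $I'_j$
and $0$ outside $\bigcup_j I_j$.
For $v \in b$ and $c \in (0,1]$, put
\[
\xi(v,c) = \min\{1,\ \rho_v + \eta(c),\ \lambda_u\} \ ,
\]
where $c \in I_j$ and $u$ is the first node of $b$ above $v$ which violates $j$;
omit $\lambda_u$ if there is no such $j$ or $u$.
Then $\xi(v,c) \ge \rho_v$, and $\xi(v,c)$ is continuous in $c$.

\begin{definition}
\label{def-legal}
The \emph{legal} patterns on $b$ are the following, where $S \subseteq b$
is finite except in \textup{(L1)}:
\begin{itemize}
\item[\textup{L1.}] $P_S$, where $S$ has order type $\omega$.
\item[\textup{L2.}] $P_S^\xi$.
\item[\textup{L3.}] $P_S^{\xi(v,c)}$ with $c_v$ changed to $c$, where $v \in b$,
$S \subseteq (\es,v]$, and $0 < c \le 2^{-k(v)} A_S$.
\item[\textup{L4.}] Let $v \in b$, $s \in J_v$, and let $S$ lie below $J_v$.
Start either with $P_S^\xi$, where $\lambda_v \le \xi \le \rho_v$, or with the
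pattern of \textup{(L3)}; in the second case, replace $\xi(v,c)$ by $\rho_v$ if
$c \in I_j$ for some $j > N(s,v)$. Then add $A_S$ to $z_u$ for all $u \in [s,v)$.
\end{itemize}
We call $S$ the \emph{stem}, and the value of $\xi$ used the \emph{threshold}.
\end{definition}

In (L4), the pattern below $v$ is $P_{S \cup \{s\}}$, and the step at $s$ is
wholly or partly \emph{erased} at $v$.
A pattern is legal iff its restrictions to the sets $(\es,t]$, for $t \in b$, are legal,
and a legal pattern extends to every longer branch.
Note that:
\[
\text{If the stem end-extends a finite $S$, the pattern is uniformly within $2A_S$ of $P_S$.}
\tag{$\dag$}
\]

If a legal pattern is not plain, its \emph{break} is the first $v$
such that it is not plain on $(\es,v]$. Below $v$ it is then some finite $P_S$,
and the values $z_v, c_v$ tell which of (L2)--(L4) applies, and with what parameters.
So the rest of the pattern is determined. The next two lemmas are now
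read off from Definition \ref{def-legal}.

\begin{lemma}
\label{lem-values}
Fix a legal pattern below $t$. If it is not a finite plain pattern,
it has exactly one legal extension to $t$. If it is $P_S$ with $S$ finite,
then the legal values of $z_t$ form the interval $[a_S,\, a_S + A_S]$,
which is enlarged to $[a_{S \setminus J_t},\, a_S + A_S]$ when $|S \cap J_t| = 1$.
The legal values of $c_t$ then form the interval $[0,\, 2^{-k(t)} A_{S'}]$
if $z_t = a_{S'}$, where $S'$ is $S$ or $S \cup \{t\}$ or
\textup(in the enlarged case\textup) $S \setminus J_t$; for other $z_t$,
only $c_t = 0$ is legal.
\end{lemma}

\begin{lemma}
\label{lem-break}
Consider a legal pattern on $b$ with break $v$.
\begin{itemize}
\item[1.] Its threshold is at least $\lambda_v$; $c_v \le 2^{-k(v)}$;
and $c_u = 0$ for $u \ne v$.
\item[2.] If it agrees with a finite $P_S$ on an initial part of $b$ containing $S$,
and $k(v) > k(S)$, then its stem end-extends $S$.
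\item[3.] Assume that $v \le m \in b$, and that $c_v$ lies in no $I_j$ with
$|\sigma_j| < k(m)$. Then there is an $e \in 2$ such that, on every branch through $me$,
the legal pattern with the same values on $(\es,m]$ has threshold at most $\rho_m$.
\end{itemize}
\end{lemma}

For (2), a step of $S$ cannot be erased at $v$, by $(*)$. For (3), either
the threshold is at most $\rho_v$, or $c_v \in I_j$ and one of $m0, m1$ violates $j$.

\begin{lemma}
\label{lem-closed}
On $(\es,t]$, the legal patterns form a closed set, and so do the plain patterns.
\end{lemma}
\begin{proof}
Take a sequence of legal patterns, with stems $S_l$. Passing to a subsequence,
we may assume that they all have the same type, that the real parameters converge,
and that each parameter which is a node (including the $i$th element of $S_l$,
for each $i$) is eventually undefined, constant, or strictly increasing.
There are three cases.

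(i) For every $i$, the $i$th element of $S_l$ is eventually constant.
By $(\dag)$, the limit is an infinite plain pattern.

(ii) For some finite $S$, $S_l$ end-extends $S \cup \{s_l\}$, where $s_l \uparrow s$.
Then $A_{S \cup \{s_l\}} \to 0$, so by $(\dag)$ the limit is $P_{S \cup \{s\}}$.

(iii) $S_l = S$ for a fixed finite $S$. This already proves the lemma for plain
patterns, and type (L2) is clear. For (L3) and (L4), let $v_l, c_l, s_l$
be the parameters. If $v_l \uparrow v$, then $c_l \to 0$, and each node lies in only
finitely many of the $[s_l,v_l)$, so the limit has type (L2).
So, let $v_l = v$. Put $s_l = v$ in type (L3), and let $s$ be the limit of the $s_l$.
The term $A_S$ added on $[s_l,v)$ converges to the same term on $[s,v)$,
and $N(s_l,v) \to N(s,v)$. If there are no messages, or if $c_l \to c > 0$,
the limit is therefore the pattern with the limiting parameters.
If $c_l \to 0$ and $s = v$, the limit has type (L2).
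If $c_l \to 0$ and $s < v$, then the thresholds are eventually $\rho_v$,
and the limit has type (L4).
\end{proof}

We turn to the tags. Fix $\pi : \omega_1 \to \QQQ \cap [0,1]$ which takes each
value on a stationary set.

\begin{definition}
Let $S \subseteq (\es,t]$ have order type at most $\omega$.
If $t$ is a successor node, $\Delta_t(S) = \{0\}$.
If $t$ is a limit node, let $S^1 = S \cap (J_t \cup \{t\})$ and
$S^0 = S \setminus S^1$, and put
\[
\Delta_t(S) =
\begin{cases}
\{0\} & \text{if } S^1 = \es, \\
[0, A_{S^0}] & \text{if } |S^1| = 1, \\
\{\min(\pi(|s|), A_{S^0})\} & \text{if } |S^1| \ge 2 \text{ and } s = \min S^1.
\end{cases}
\]
\end{definition}

\begin{lemma}
\label{lem-tag}
The map $P_S \mapsto \Delta_t(S)$ has a closed graph.
\end{lemma}
\begin{proof}
Let $t$ be a limit node, and let $P_{S_l} \to P_S$ as in case (i) or (ii) above.
If $S^1 = \es$, then $A_{S_l^0} \to 0$.
Otherwise $S_l^0 = S^0$ for large $l$, which suffices when $|S^1| = 1$.
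When $|S^1| \ge 2$, we also have $|S^1_l| \ge 2$ and $\min S^1_l = \min S^1$
for large $l$.
\end{proof}

\section{Constructing $K$}
\label{sec-K}

Each node $t \ne \es$ carries three \emph{coordinates} $z_t, d_t, c_t$,
in that order. The coordinates \emph{earlier} than a coordinate $\kappa$ at $t$
are those at nodes below $t$, and those at $t$ which precede $\kappa$.
Let $Y$ be the cube on all the coordinates, let $Y_\kappa$ be the cube on
those earlier than $\kappa$, and let
$\Omega_\kappa = (\omega \cup \{\infty\}) \times Y_\kappa$, a compact metric space.

Let $\tau_n(d) = \max(0, \min(d,\, 2^{1-n} - d))$, and let $\tau_\infty = 0$.
So $\tau_n \le 2^{-n}$; $\tau_n(d) = d$ for $d \le 2^{-n}$; and
$\tau_n(d) = 0$ for $d \ge 2^{1-n}$.

\begin{definition}
Let $(x,y) \in B \times Y$, and let $\kappa$ be a coordinate at $t$.
The \emph{input} of $(x,y)$ at $\kappa$ is $(n,y') \in \Omega_\kappa$, where
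$n = n_t(x)$, and $y'$ consists of the earlier coordinates of $y$,
with $\tau_n$ applied to each tag.
\end{definition}

The input depends continuously on $(x,y)$.
We shall choose interval-valued maps $\Phi_\kappa$ on the $\Omega_\kappa$,
and require that $y_\kappa$ lie in the value of $\Phi_\kappa$ at the input.
We call $y \in Y_\kappa$ \emph{regular} if its tags are $0$ and its heights
and messages are part of a legal pattern. For regular $y$, let
$L_\kappa(y)$ be the interval of legal values of $\kappa$ if $\kappa$ is $z_t$ or $c_t$.
If $\kappa$ is $d_t$, then $L_\kappa(y)$ is defined only when the heights and messages
of $y$ are those of a plain pattern $P_S$, and it is $\Delta_t(S)$.
By Lemmas \ref{lem-closed} and \ref{lem-tag}, $L_\kappa$ has a closed graph.

Next, we prescribe some values at finite $n$. They let a small message or tag
dictate the coordinates at $t$. Fix $t \ne \es$ and $1 \le n < \omega$.
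When $t$ is a successor node, $m$ denotes its predecessor, and we make the
same choices for $m0$ and $m1$.

Call $t$ \emph{$n$--critical} if it is a successor node and $r_n \in D_t \setminus D_m$.
For successor $t$, let $t^{[n]} = m$. For limit $t$, choose $t^{[n]} \in (\es,t)$
so that no node of $(t^{[n]},t)$ is $n$--critical, or has index $\le n$, or
immediately succeeds a node of index $\le n$. Let
\[
R(t,n) = \{v \in (\es,t) : k(v) \le n \text{ or } v = t^{[n]}\}, \qquad
\SSS(t,n) = \{S \subseteq (\es,t) : k(S) \le n\} \ .
\]
Both sets are finite. Choose a code $j(t,n) = (i,\varepsilon,n,\sigma)$,
where $(i,\varepsilon)$ is $(k(m),0)$ for successor $t$ and $(k(t),1)$ for limit $t$,
such that no node below $t$ violates it, and with $\sigma$ so long that
\[
I_{j(t,n)} \subseteq (0,\ 2^{-n}\, 2^{-k(v)} A_S] \quad
\text{ for all } v \in R(t,n) \text{ and } S \in \SSS(t,n) \ . \tag{$\ddag$}
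\]
Distinct nodes on a branch never receive the same code.
Fix continuous $\chi_j : [0,1] \to [0,1]$, vanishing outside $I_j$ and mapping
$I'_j$ onto $[0,1]$.

For $S \in \SSS(t,n)$, define a set $Z$ as follows. For limit $t$, it is the
interval of legal values of $z_t$ after $P_S$. For successor $t$, it is a set of pairs,
one entry for $z_{m0}$ and one for $z_{m1}$: it is the square $[a_S,\, a_S + A_S]^2$
if $k(m) > n$, and it is the set of points of this square with some entry
equal to $a_S + A_S$ if $k(m) \le n$.
Choose a continuous $\Theta_{t,n,S} : [0,1] \to Z \times [0,1] \times [0,1]$
which maps each of $[0,\frac12]$ and $[\frac12,1]$ onto this Peano continuum.
Unless $t$ is a successor node with $k(m) \le n$, arrange that
$\Theta_{t,n,S}(0)$ is $(a_S,0,0)$ or $((a_S,a_S),0,0)$.

\begin{definition}
\label{def-presc}
Let $\kappa$ be a coordinate at $t$, let $n < \infty$, and let $(n,y) \in \Omega_\kappa$.
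Let $y^*$ be $y$ with all tags and messages replaced by $0$.
Then $(n,y)$ is \emph{controlled} if all tags and messages of $y$ are at most $2^{-n}$,
the heights of $y$ below $t$ are those of $P_S$ for some $S \in \SSS(t,n)$, and,
when $\kappa \ne z_t$, either $z_t \in \{a_S,\, a_S + A_S\}$, or
$\kappa = c_t$, $|S \cap J_t| = 1$, and $z_t = a_{S \setminus J_t}$.

With $j = j(t,n)$, its \emph{signal} $\zeta$ is the maximum of $0$,
the numbers $\chi_j(c_v)$ for $v \in R(t,n)$, and, if $t$ is $n$--critical and
$S \ne \es$, the number $\frac12 \chi_j(d_{\max S})$.
The \emph{prescribed value} of $z_t$ is given by the first component of
$\Theta_{t,n,S}(\zeta)$. The prescribed value of $d_t$ or $c_t$ is the point of
$L_\kappa(y^*)$ nearest to the second or third component, respectively.
\end{definition}

\begin{conditions}
\label{cond}
Each $\Phi_\kappa$ maps $\Omega_\kappa$ to the non-empty closed subintervals
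of $[0,1]$, where points count as intervals, and:
\begin{itemize}
\item[1.] $\Phi_\kappa$ has a closed graph.
\item[2.] $\Phi_\kappa(\infty,y) = L_\kappa(y)$ whenever $L_\kappa(y)$ is defined.
All other values of $\Phi_\kappa$ are points.
\item[3.] $\Phi_\kappa$ takes the prescribed value at each controlled input.
\item[4.] Let $m \ne \es$, and let $S \subseteq (\es,m]$ be finite.
Then $(\infty,P_S)$, with tags $0$, has a neighborhood $U$ in
$\Omega_{z_{m0}} = \Omega_{z_{m1}}$ such that
\[
\Phi_{z_{m0}}(n,y) + \Phi_{z_{m1}}(n,y) \ge 2a_S + A_S
\]
whenever $(n,y) \in U$, $n < \infty$, and the pattern of $y$ agrees with $P_S$
on $(\es,u]$ for each $u \in (\es,m]$ with $k(u) \le k(S)$.
\end{itemize}
\end{conditions}

Condition (4) says that, on a common input, the two successors of $m$
cannot both imitate $P_S$. To obtain it, we need a variant of Dugundji's
extension theorem \cite{Du}. A \emph{box} is a product of closed intervals,
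and its \emph{top} is its coordinatewise largest point.

\begin{lemma}
\label{lem-ext}
Let $G \ne \es$ be closed in a compact metric space $\Omega$, and let $\Phi$ map $G$ to
boxes in $[0,1]^N$ and have a closed graph. Let $E_1, E_2, \ldots$ be closed
sets which meet $G$ and have diameters tending to $0$. Assume that the
coordinates of the top of $\Phi(g)$ have sum at least $\beta_i$ for all $g \in G \cap E_i$.
Then $\Phi$ extends to $\Omega$ so that its graph is closed, it is point-valued off $G$,
and the coordinates of $\Phi(w)$ have sum at least $\beta_i$ for all
$w \in E_i \setminus G$.
\end{lemma}
\begin{proof}
Put $E_0 = \Omega$. The $E_i$ are locally finite off $G$.
For $w \notin G$ and each $i$ with $w \in E_i$, let $g_i(w)$ be a point
of $G \cap E_i$ nearest to $w$. Let $f(w)$ be the coordinatewise maximum of
the tops of these $\Phi(g_i(w))$. Choose an open $V_w \ni w$, inside the ball of radius
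$\frac12 \dist(w,G)$ about $w$, which misses each $E_i$ not containing $w$.
Take a locally finite partition of unity $\varphi_w$ on $\Omega \setminus G$
subordinate to the $V_w$, and put $\Phi(w') = \sum_w \varphi_w(w') f(w)$.
If $w' \in E_i$, then only points $w \in E_i$ contribute, which gives the inequality.

Now let $w_l \to g \in G$, with $w_l \in E_{i_l} \setminus G$.
Then $g_{i_l}(w_l) \to g$: along a subsequence with $i_l$ constant, $g$ itself lies in
$G \cap E_{i_l}$, and if $i_l \to \infty$, the diameters tend to $0$.
Since $\Phi(g)$ is a box, it follows that $f(w)$ accumulates only in $\Phi(g)$ as $w \to g$.
The same holds for the extension, because $\Phi(g)$ is convex and
$w' \in V_w$ implies $\dist(w,g) \le 2\dist(w',g)$.
\end{proof}

\begin{lemma}
There are maps $\Phi_\kappa$ satisfying Conditions \ref{cond}.
\end{lemma}
\begin{proof}
Let $G \subseteq \Omega_\kappa$ consist of the controlled inputs and the $(\infty,y)$
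for which $L_\kappa(y)$ is defined. Conditions (2) and (3) define $\Phi_\kappa$ on $G$.
For fixed $n < \infty$, the controlled inputs form a closed set, on which the
prescribed value is continuous. Also, a controlled $(n,y)$ has $y$ uniformly
within $2^{-n}$ of $y^*$, and its prescribed value lies in $L_\kappa(y^*)$.
Since $L_\kappa$ has a closed graph, $G$ is closed and $\Phi_\kappa$ has a closed graph on $G$.
Except for the coordinates mentioned in (4), we extend by Lemma \ref{lem-ext},
using no sets $E_i$.

For $m \ne \es$, treat $z_{m0}$ and $z_{m1}$ together; they have the same $G$,
and we let $\Phi = \Phi_{z_{m0}} \times \Phi_{z_{m1}}$.
Fix $\varepsilon > 0$ below all the $I_j$ with $|\sigma_j| < k(m)$.
For each of the countably many finite $S \subseteq (\es,m]$, choose a closed
neighborhood $U_S$ of $(\infty,P_S)$ on which $n \ge k(m)$, $z_m < a_S + A_S$,
and $c_v < \varepsilon$ for the finitely many $v \le m$ with $2^{-k(v)} \ge \varepsilon$.
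Do this so that the diameters tend to $0$.
Let $E_S$ be the set of inputs in $U_S$ which agree with $P_S$ as in (4).
By Lemma \ref{lem-ext}, it is sufficient to show that the top of $\Phi(n,y)$
has sum at least $2a_S + A_S$ whenever $(n,y) \in G \cap E_S$.

If $n < \infty$, or if $n = \infty$ and $y$ is plain, then the heights of $y$ are those
of a $P_{S'}$, where $S'$ end-extends $S$. Since $z_m < a_S + A_S$, we have $S' = S$.
The inequality follows from the definition of $Z$ in the first case, and
from Lemma \ref{lem-values} in the second.
Otherwise, $y$ is legal and has a break $v$. The agreement with $P_S$ implies that
$k(v) > k(S)$. By Lemma \ref{lem-break}(2), the stem end-extends $S$, so it
equals $S$, again because $z_m < a_S + A_S$. Thus both $z_{me}$ are at least $a_S$.
Since $c_v < \varepsilon$, Lemma \ref{lem-break}(3) shows that one of them is $a_S + A_S$.
\end{proof}

\begin{definition}
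$K$ is the set of $(x,y) \in B \times Y$ such that each $y_\kappa$ lies in
the value of $\Phi_\kappa$ at the input of $(x,y)$.
Such a point lies \emph{over} $x$. A coordinate is \emph{free} for it if that
value of $\Phi_\kappa$ is not a point.
\end{definition}

By (1), $K$ is compact. Points of $K$ may be built by recursion on the
coordinates. By (2), the patterns on $b(x)$ of the points over $x$ are exactly
the legal ones. A coordinate at $t$ can be free only if $t \in b(x)$ and the
pattern below $t$ is finite and plain. If a point over $x$ agrees with $p = (x,y)$
at all coordinates which are free for $p$, then it equals $p$, by induction.
In particular, the set of points over $x$ is metrizable.
But $K$ is not metrizable: for every $t$, there are two points which
agree on $B$ and at all levels below $|t|$, have pattern $P_\es$ below $t$,
and differ at $z_t$.

\section{Closed Subsets of $K$}
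\label{sec-closed}

In this section we prove:

\begin{theorem}
\label{thm-K}
$K$ is HS and HL.
\end{theorem}

Throughout, $F$ is a closed subset of $K$, and $S$ is finite.
We say that $F$ \emph{shows} $S$ at $(x,\alpha)$ if $x|\alpha$ exists,
$S$ lies below it, and $F$ has a point over $x$ whose pattern below $x|\alpha$ is $P_S$.
A \emph{fork} is a triple $(m,x^0,x^1)$ with $x^e \in B_{me}$.
A \emph{matched pair} for this fork consists of points $p^0, p^1 \in F$, over $x^0,x^1$,
which have the same pattern on $(\es,m]$.

We begin by using Condition (4) to show that $F$ cannot keep to one plain pattern.

\begin{lemma}
\label{lem-dev}
For each $S$ and $\gamma < \omega_1$, there is a countable $\gamma' > \gamma$
such that: if $(m,x^0,x^1)$ is a fork, $|m| \ge \gamma'$, and $F$ shows $S$ at both
$(x^e,\gamma')$, then there is a matched pair whose pattern agrees with $P_S$ below
level $\gamma$, but not below level $\gamma'$.
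\end{lemma}
\begin{proof}
We may assume that $S$ lies below level $\gamma$. Suppose that the lemma fails.
For each $\alpha > \gamma$, fix a fork $(m_\alpha,x^0_\alpha,x^1_\alpha)$ which is a
counterexample for $\gamma' = \alpha$, and points $p^e_\alpha \in F$ over $x^e_\alpha$
with pattern $P_S$ below level $\alpha$. Obtain $\Sigma$ from the $m_\alpha$
as in Lemma \ref{lem-sub}. Take a node of $\Sigma$ with as many nodes of
index $\le k(S)$ at or below it as possible, and extend it properly to a $u_0 \in \Sigma$
with $|u_0| \ge \gamma$. Then all nodes of $\Sigma$ from $u_0$ on have index
greater than $k(S)$.

For each $w \ge u_0$ which splits in $\Sigma$ and each $i \in 2$, choose
$\alpha = \alpha(w,i) > |w| + 1$ with $wi \le m_\alpha$. Write
$m^i_w, x^{ie}_w, p^{ie}_w$ for $m_\alpha, x^e_\alpha, p^e_\alpha$.
On $(\es,w]$, the four points $p^{ie}_w$ have pattern $P_S$. By $(*)$, they have only
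finitely many non-zero tags there, all below $u_0$.
So, there are an $\varepsilon > 0$ and an uncountable set $W$ of such $w$ on which
$q(w)$, $q(m^0_w)$, and $q(m^1_w)$ are constant, and all these tags are either $0$
or at least $\varepsilon$. Note that $W$ is an antichain.
Since $B^4$ is second countable, there are $w \in W$ and $w_l \in W \setminus \{w\}$
such that $x^{ie}_l := x^{ie}_{w_l}$ converges to $x^{ie}_w$ for all $i,e$.
Let $p^{ie}_l = p^{ie}_{w_l}$.

Let $u_l$ be the least node $\le w$ which is not $\le w_l$; then $u_l > u_0$.
Below $u_l$, the four $p^{ie}_l$ have pattern $P_S$, and tags which are $0$ or at least
$\varepsilon$. For $u \in [u_l,m^i_w]$, the numbers $n_u(x^{ie}_l)$ are finite,
and they tend to $\infty$ with $l$, uniformly in $u$.
So for large $l$, the tags below $u_l$ are replaced by $0$ in the inputs at all such $u$.
Furthermore:
\begin{itemize}
\item[a.] If $u \le m^i_w$, then $n_u(x^{i0}_l) = n_u(x^{i1}_l)$,
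since these two points agree on the rationals below $q(m^i_{w_l}) = q(m^i_w)$.
\item[b.] If $u \le w$, then all four $n_u(x^{ie}_l)$ are equal,
since the four points agree on the rationals below $q(w_l) = q(w)$.
\item[c.] $n_{w0}(x^{00}_l) = n_{w1}(x^{10}_l)$, since in addition
$x^{ie}_l(q(w)) = i$.
\end{itemize}
At finite $n$, each coordinate is a function of its input. So by induction,
for large $l$, $p^{i0}_l$ and $p^{i1}_l$ have the same coordinates on $[u_l,m^i_w]$,
and all four points have the same coordinates on $[u_l,w]$.
Hence the input of $p^{00}_l$ at $z_{w0}$ equals the input of $p^{10}_l$ at $z_{w1}$;
call it $g_l$.

Take limits along a free ultrafilter on $\omega$, and let $p^{ie} = \lim_l p^{ie}_l$.
Then $p^{i0},p^{i1}$ is a matched pair for the fork numbered $\alpha(w,i)$, and its
pattern agrees with $P_S$ below level $\gamma$. Since that fork is a counterexample,
the pattern is $P_S$ on all of $(\es,wi]$.
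Thus $g_l \to (\infty,P_S)$, and $\Phi_{z_{w0}}(g_l) + \Phi_{z_{w1}}(g_l) \to 2a_S$.
But $g_l$ agrees with $P_S$ on $(\es,u_0]$, so this contradicts Condition (4).
\end{proof}

Let $C_0$ be the club of limit $\delta$ such that this $\gamma'$ is less than $\delta$
whenever $\gamma < \delta$ and $S$ lies below level $\delta$.

\begin{lemma}
\label{lem-fork}
Assume that $\delta \in C_0$, $(m,x^0,x^1)$ is a fork, $|m| \ge \delta$,
and $F$ shows $S$ at both $(x^e,\delta)$. Let $v = x^0|\delta = x^1|\delta$.
Then for some $e$, $F$ has a point over $x^e$ whose pattern on $b(x^e)$ is $P_S^\xi$,
where $\lambda_v \le \xi \le \rho_m$.
\end{lemma}
\begin{proof}
First, for each $\gamma < \delta$ there is a matched pair whose pattern agrees with $P_S$
below level $\gamma$, and is not a finite plain pattern below $v$.
To see this, take $\gamma$ above $S$, and apply Lemma \ref{lem-dev}.
If the resulting pattern below $v$ is a finite $P_{S_1}$, then $S_1$ properly
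end-extends $S$, and $F$ shows $S_1$ at both $(x^e,\delta)$. In that case, apply
Lemma \ref{lem-dev} to $S_1$ and a larger $\gamma_1 < \delta$ above $S_1$, and so on.
If this never stops, a cluster point of the pairs obtained is a matched pair whose
pattern begins with an infinite plain pattern below $v$.

Now take such pairs for a sequence $\gamma_l$ increasing to $\delta$.
The patterns of the $l$th pair on $b(x^0)$ and $b(x^1)$ either are infinite and plain,
or have a common break $v_l$ with $\gamma_l \le |v_l| < \delta$.
In either case they have a common stem, which lies below $v$. For large $l$, the stem
end-extends $S$, by Lemma \ref{lem-break}(2).

Suppose that, for infinitely many $l$, the stem has a next node $s_l$ after $S$.
Then $\gamma_l \le |s_l| < \delta$, so by $(\dag)$ these patterns converge to
$P_{S \cup \{v\}} = P_S^{\lambda_v}$.
Otherwise, the stem is eventually $S$, and $k(v_l) \to \infty$.
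Then the messages tend to $0$, and any erased step lies in $J_{v_l}$ and so disappears
in the limit. By Lemma \ref{lem-break}(1,3), for some $e$ and infinitely many $l$,
the threshold on $b(x^e)$ lies in $[\lambda_{v_l},\rho_m]$.
In both cases, a cluster point is as required.
\end{proof}

\begin{lemma}
\label{lem-step}
There is a club $C_1$ such that if $\delta \in C_1$ and $F$ shows $S$ at $(x,\delta)$,
then $F$ has a point over $x$ whose pattern on $b(x)$ is $P_{S \cup \{x|\delta\}}$.
\end{lemma}
\begin{proof}
Fix $S$, and a $\gamma > 0$ above $S$. We claim that there is a countable $\gamma'' > \gamma$
such that whenever $F$ shows $S$ at $(x,\gamma'')$, it has a point over $x$ with pattern
$P_S^\xi$ on $b(x)$, where $\lambda_{x|\gamma} \le \xi \le \lambda_{x|\gamma''}$.
If not, choose a counterexample $x_\alpha$ for each $\alpha > \gamma$, and obtain
$\Sigma$ from the nodes $x_\alpha|\alpha$. Fix $\delta \in C_0$ above $\gamma$,
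and an $m$ which splits in $\Sigma$, with $|m| \ge \delta$. For $e \in 2$, choose
$\alpha_e > |m| + 1$ with $x_{\alpha_e} \in B_{me}$.
Applying Lemma \ref{lem-fork} to $(m,x_{\alpha_0},x_{\alpha_1})$ gives a contradiction.

Let $C_1$ be the club of limit $\delta$ closed under $(S,\gamma) \mapsto \gamma''$.
Given $x$ and $S$, apply the claim and let $\gamma$ increase to $\delta$.
The thresholds converge to $\lambda_{x|\delta}$.
\end{proof}

Let $C_2$ be the club of $\delta \in C_1$ such that $\pi$ takes each of its values
on an unbounded subset of $C_1 \cap \delta$.

\begin{lemma}
\label{lem-gettag}
Assume that $\delta \in C_2$, $F$ shows $S$ at $(x,\delta)$, $v = x|\delta$,
and $S \cap J_v = \es$. Then for each $e \in [0,A_S]$, $F$ has a point over $x$
with pattern $P_{S \cup \{v\}}$ on $b(x)$ and with $d_v = e$.
\end{lemma}
\begin{proof}
Since $F$ is closed, we may assume that $e$ is rational. Choose $s < s'$ in $J_v$,
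with levels in $C_1$ and $\pi(|s|) = e$. By two applications of Lemma \ref{lem-step},
$F$ has a point over $x$ with pattern $P_{S \cup \{s,s'\}}$ on $b(x)$.
This point has $d_v = e$, by the definition of $\Delta_v$.
Now let $s \uparrow v$, and take a cluster point.
\end{proof}

The next lemma explains the prescribed values. An arbitrary message or tag
on the branch of $\bar x$ lets us dictate what happens along another branch.

\begin{lemma}
\label{lem-steer}
Let $p \in K$ lie over $x$, let $t \in b(x)$, and assume that the pattern of $p$
below $t$ is a finite $P_{S'}$. Let $\bar x \in B \setminus B_t$, with
$n := n_t(\bar x) \ge k(S')$. Let $s$ be the least node of $(\es,t]$ outside $b(\bar x)$,
and let $S = S' \cap (\es,s)$. Assume one of the following:
\begin{itemize}
\item[a.] There is a $v \in (\es,s)$ above $S$, with $k(v) \le n$, such that for each
$c \in (0,\, 2^{-k(v)} A_S]$, $F$ has a point over $\bar x$ whose pattern on $(\es,v]$
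is $P_S$, except that $c_v = c$.
\item[b.] $S \ne \es$, and for each $e \in [0,A_S]$, $F$ has a point over $\bar x$
with pattern $P_S$ below $s$ and with $d_{\max S} = e$.
\end{itemize}
Then $F$ has a point over $\bar x$ with $c_u \le 2^{-n}$ for all $u < t$,
which agrees with $p$ at all $z_u$ for $u \le t$, at those $d_u$ for $u \in [s,t]$
which are free for $p$, and at $c_t$ if it is free for $p$.
\end{lemma}
\begin{proof}
Write $n_u$ for $n_u(\bar x)$. Note that $s$ is a successor node and is $n_s$--critical.
Start at $t$, and pass repeatedly from $u$ to $u^{[n_u]}$ until $s$ is reached.
We do not jump over $s$: if $u > s$ is a limit node, the $n_u$--critical node below
$u$ lies in $[s, u^{[n_u]}]$. This produces $s = t_0 < \cdots < t_l = t$.
Let $n_i = n_{t_i}$ and $j_i = j(t_i,n_i)$; then $n_0 \ge \cdots \ge n_l = n$.
If $t_{i-1} < u < t_i$, then $n_u = n_i$, and $u$ is not $n_u$--critical,
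has index greater than $n_u$, and does not immediately succeed a node of index $\le n_u$.
So the $t_i$ include all nodes of $S' \setminus S$. By $(*)$, they also include all
$u \in [s,t]$ for which $d_u$ is free for $p$.

For $i = l, \ldots, 0$, choose $\zeta_i \in [\frac12,1]$ and $c^i \in I'_{j_i}$
with $\chi_{j_i}(c^i) = \zeta_i$, so that the three components of
$\Theta_{t_i,\, n_i,\, S' \cap (\es,t_i)}(\zeta_i)$ specify the height of $p$ at $t_i$,
the tag of $p$ at $t_i$, and the message $c^{i+1}$. Here $c^{l+1}$ is the message of $p$ at $t$.
In case (b), we instead take $\zeta_0 \in [0,\frac12]$, and $e \in I'_{j_0}$ with
$\frac12 \chi_{j_0}(e) = \zeta_0$.

In case (a), let $\bar p \in F$ be the given point with $c_v = c^0$; this is
permitted by $(\ddag)$. Since $\eta(c^0) = 1$ and no node below $s$ violates $j_0$,
the pattern of $\bar p$ below $s$ is $P_S$, except at $c_v$.
In case (b), let $\bar p$ be the given point with $d_{\max S} = e$;
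by $(\ddag)$, $e \le A_S$ and $\tau_{n_0}(e) = e$.

We check, by induction on $u \in [s,t]$, that $\bar p$ has the same height as $p$ at $u$,
and that for $u < t$ its message is $c^{i+1}$ if $u = t_i$, and $0$ if $u$ is no $t_i$.
The input at $z_u$ is controlled: the heights below $u$ are those of $P_{S'}$,
and each non-zero message below $u$ is some $c^i \le 2^{-n_i} \le 2^{-n_u}$.
If $u$ is no $t_i$, then no message below $u$ lies in $I_{j(u,n_u)}$, and $u$ is not
$n_u$--critical. So the signal is $0$, which leaves the height unchanged and gives
message $0$. If $u = t_i$, the signal is $\zeta_i$. For $i = 0$ in case (b), it comes from
the tag $e$. Otherwise it comes from $c^i$, which sits at a node of $R(t_i,n_i)$;
no other message contributes, and a tag contributes at most $\frac12$.
So the height at $t_i$ is as specified. So is the tag, if it is free for $p$.
So is the message: $c^{i+1}$ is a legal value by $(\ddag)$ when $i < l$, and
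the input at $c_t$ is controlled when $c_t$ is free for $p$.
\end{proof}

From now on, $M$ denotes a countable elementary submodel of a suitably large $H(\theta)$,
containing $F$ and all the objects used to define $K$.
If $\bar x \in B \cap M$, then $b(\bar x) \subseteq M$, so $b(\bar x)$ has no node
at level $M \cap \omega_1$.

\begin{lemma}
\label{lem-getmsg}
There is a club $C_3$ such that if $\delta \in C_3$, $F$ shows $S$ at $(x,\delta)$,
$v = x|\delta$, and $S \cap J_v = \es$, then for each $c \in (0,\, 2^{-k(v)} A_S]$,
$F$ has a point over $x$ whose pattern on $(\es,v]$ is $P_S$, except that $c_v = c$.
\end{lemma}
\begin{proof}
It is sufficient to consider $\delta = M \cap \omega_1$, with $C_2 \in M$.
Fix $s \in J_v$ with $|s| \in C_2$ and $k(s) > k(S)$, so that $S \cap J_s = \es$.
By (L4), there is a $p \in K$ over $x$ with pattern $P_{S \cup \{s\}}$ below $v$,
$z_v = a_S$, and $c_v = c$. By elementarity, every neighborhood of $x$ contains an
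$\bar x \in M$ such that $s \in b(\bar x)$ and $F$ shows $S$ at $(\bar x,|s|)$.
Then $n := n_v(\bar x)$ is finite, and it is large if $\bar x$ is close to $x$.
By Lemma \ref{lem-gettag}, case (b) of Lemma \ref{lem-steer} applies, with $t = v$
and $S' = S \cup \{s\}$. So $F$ has a point over $\bar x$ with the heights of $P_S$
below $s$, with messages at most $2^{-n}$ below $v$, and with $z_v = a_S$ and $c_v = c$.
Let $s \uparrow v$ and $\bar x \to x$, and take a cluster point.
\end{proof}

\begin{lemma}
\label{lem-sat}
Let $\delta = M \cap \omega_1$, and let $F_M$ be the closure of the set of points of $F$
which lie over members of $B \cap M$. Assume that $p \in K$ and $p' \in F$ lie over the
same $x$, and agree at all coordinates of level less than $\delta$. Then $p \in F_M$.
\end{lemma}
\begin{proof}
Suppose first that no coordinate of level $\ge \delta$ is free for $p$.
Then $p$ is determined by $x$ and its coordinates below level $\delta$, so $p = p'$.
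By compactness, $p$ has a local base of sets in $M$. Each of these meets $F \cap M$,
so $p \in F_M$.

Otherwise, $x|\delta$ exists, and the pattern of $p$ below it is a finite $P_S$.
Consider any $t \in b(x)$ with $|t| \ge \delta$ below which the pattern of $p$
is a finite $P_{S'}$. We shall find a point of $F_M$ over $x$ which agrees with $p$
on $(\es,t]$. This is sufficient: by compactness, some point of $F_M$ over $x$
then agrees with $p$ at all coordinates free for $p$, and so equals $p$.

Fix $u_0 < x|\delta$ above all the nodes below $x|\delta$ of index $\le k(S)$.
Let $U \in M$ be a closed neighborhood of $p$ which restricts only finitely many
tags at nodes below $u_0$, and let $F' = F \cap U$. Then $p' \in F' \in M$.
The club $C_3$ for $F'$ may be taken in $M$, so there is a $v \in (u_0, x|\delta)$
whose level is in that club. By $(*)$, $S \cap J_v = \es$.
Every neighborhood of $x$ contains an $\bar x \in M$ such that $v \in b(\bar x)$ and
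$F'$ shows $S$ at $(\bar x,|v|)$. Here $x|\delta \notin b(\bar x)$.
For $\bar x$ close to $x$, Lemma \ref{lem-getmsg} shows that case (a) of
Lemma \ref{lem-steer} applies to $F'$, $p$, and $t$.

Let $\bar x \to x$, and take a cluster point $p^*$ of the points so obtained.
Then $p^* \in F_M \cap U$ lies over $x$. It has the heights of $p$ on $(\es,t]$,
and it has zero messages below $t$. It agrees with $p$ at $c_t$ if that is free, and at
the free tags on $[x|\delta,t]$; by $(*)$, no tag on $[u_0,x|\delta)$ is free.
A coordinate on $b(x)$ which is not free is determined by the earlier heights and messages.
So $p^*$ agrees with $p$ on $(\es,t]$, except perhaps at tags below $u_0$.
Shrinking $U$ and taking another cluster point removes this exception.
\end{proof}

\begin{proofof}{Theorem \ref{thm-K}}
Let $F$ be closed, and fix $M$. By Lemma \ref{lem-sat}, $F$ is the full preimage of its
projection to $B$ and countably many coordinates, so $F$ is a $G_\delta$.
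Thus $K$ is HL. The lemma also shows that $F = F_M$. This set is separable,
since the points over any one $\bar x$ form a metrizable compactum.
As $K$ is first countable and its closed subsets are separable, it is HS.
\end{proofof}

\section{Local Connectivity}
\label{sec-lc}

We now attach a separable metric space to $K$. All that we use, besides
Theorem \ref{thm-K}, is that the $\Phi_\kappa$ are interval-valued with closed graphs,
and that the free coordinates of a point over $x$ lie on $b(x)$.

Identify $B$ with $2^\omega$. Let $\Gamma$ be the infinite binary tree, viewed as a graph
with edges of length $1$, and let $\overline\Gamma = \Gamma \cup B$ be its
compactification by ends; this is a dendrite. For $\sigma \in \Gamma$,
$|\sigma|$ is its distance from the root, and $\sigma \le \sigma'$ means that $\sigma$
lies on the arc from the root to $\sigma' \in \overline\Gamma$.
For $x \in B$, let $\partial(\sigma,x)$ be the distance from $\sigma$ to the ray
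leading to $x$.

Fix a coordinate $\kappa$ and a metric $\varrho$ on $Y_\kappa$.
For $x \in B$ and $y \in Y_\kappa$, let $[f^-(x,y), f^+(x,y)]$ be the value of
$\Phi_\kappa$ at the input formed from $x$ and $y$. Then $f^+$ is upper semicontinuous and
$f^-$ is lower semicontinuous. For $\sigma \in \Gamma$, let $\Psi_\kappa(\sigma,y)$
be the interval with endpoints
\[
\inf_{x',y'} \big[ f^-(x',y') + \partial(\sigma,x') + |\sigma| \varrho(y,y') \big]
\quad\text{and}\quad
\sup_{x',y'} \big[ f^+(x',y') - \partial(\sigma,x') - |\sigma| \varrho(y,y') \big] \ .
\]

\begin{lemma}
\label{lem-psi}
\begin{itemize}
\item[1.] The endpoints of $\Psi_\kappa$ are continuous on $\Gamma \times Y_\kappa$.
\item[2.] If $\sigma \le \sigma' \le x \in B$, then
$[0,1] \supseteq \Psi_\kappa(\sigma,y) \supseteq \Psi_\kappa(\sigma',y)
\supseteq [f^-(x,y),f^+(x,y)]$.
\item[3.] If $\sigma_l \to x \in B$ and $y_l \to y$, then the intervals
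$\Psi_\kappa(\sigma_l,y_l)$ accumulate only in $[f^-(x,y),f^+(x,y)]$.
\end{itemize}
\end{lemma}
\begin{proof}
The endpoints are locally Lipschitz, which gives (1). For (2), both $\partial(\sigma,x')$
and $|\sigma|$ are non-decreasing in $\sigma$, and we may take $(x',y') = (x,y)$.
For (3), only the pairs $(x',y')$ with
$\partial(\sigma_l,x') + |\sigma_l| \varrho(y_l,y') \le 2$ matter.
These converge to $(x,y)$, so semicontinuity applies.
\end{proof}

Let $H$ be the Hilbert cube $[0,1]^{\QQQ \times 3}$. Give the three coordinates at $t$
the \emph{names} $(q(t),0)$, $(q(t),1)$, $(q(t),2)$. The coordinates on any one branch have
distinct names. For $(\sigma,r) \in \Gamma \times H$, define $y = y(\sigma,r) \in Y$
by recursion: $y_\kappa$ is the point of $\Psi_\kappa(\sigma,\cdot)$, evaluated at the
earlier coordinates of $y$, which is nearest to the entry of $r$ at the name of $\kappa$.
By Lemma \ref{lem-psi}(1), $y(\sigma,r)$ is continuous.

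\begin{definition}
$X = K \cup W \subseteq \overline\Gamma \times Y \times H$, where $K$ is identified with
$K \times \{0\}$, and $W$ is the set of all points
$w(\sigma,r) := (\sigma,\ y(\sigma,r),\ 2^{-|\sigma|} r)$, for $(\sigma,r) \in \Gamma \times H$.
\end{definition}

\begin{proofof}{Theorem \ref{thm-main}}
By Lemma \ref{lem-psi}(3), $X$ is closed, and hence compact. The set $W$ is open in $X$
and homeomorphic to $\Gamma \times H$, so it is second countable, path connected,
and locally path connected. Thus $X$ is HS and HL, by Theorem \ref{thm-K},
and $X$ has weight $\aleph_1$ because $K$ does.

Let $b$ be a branch, and let $Y^b$ be the cube on the coordinates of $b$.
The entries of $r$ at the names of these coordinates form a point $r^b \in Y^b$.
The $b$--part of $y(\sigma,r)$ depends only on $\sigma$ and $r^b$; call it $R_\sigma(r^b)$.
By induction on the coordinates, $R_\sigma$ has the following properties:
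\begin{itemize}
\item[a.] $R_\sigma$ is constant on the line segment from $r^b$ to $R_\sigma(r^b)$.
In particular, it is a retraction.
\item[b.] If $\sigma \le \sigma'$, every fixed point of $R_{\sigma'}$ is fixed by $R_\sigma$.
\item[c.] If $\sigma \le x$, the $b$--part of each point of $K$ over $x$ is fixed
by $R_\sigma$.
\end{itemize}
Here, (b) and (c) use Lemma \ref{lem-psi}(2).

Fix $p = (x,y) \in K$, let $b = b(x)$, and let $y^b$ be the $b$--part of $y$.
Choose $r_0 \in H$ with $r_0^b = y^b$. As $\sigma$ runs along the ray to $x$,
the $b$--part of $w(\sigma,r_0)$ is constantly $y^b$, by (c).
Now $p$ is the only point of $X$ over $x$ with that $b$--part, so
$w(\sigma,r_0) \to p$. Hence every point of $K$ is joined to $W$ by a path within
any of its neighborhoods. In particular, $X$ is path connected.

It remains to prove local path connectivity at $p$. For $\sigma_0 \in \Gamma$ with
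$\sigma_0 \le x$, and $V$ a neighborhood of $y^b$ in $Y^b$, let $U$ be the set of points of $X$
whose first coordinate is $\ge \sigma_0$ and whose $b$--part lies in $V$.
By compactness, the sets $U$ form a neighborhood base at $p$.
Since $R_{\sigma_0}$ is continuous and fixes $y^b$, there is a convex open $V'$ with
$y^b \in V' \subseteq V$ and $R_{\sigma_0}(V') \subseteq V$.
Let $U'$ be the open set of points whose first coordinate is strictly above $\sigma_0$ and
whose $b$--part lies in $V'$. We show that each point of $U'$ is joined to $w(\sigma_0,r_0)$
by a path in $U$.

By the preceding paragraph, we may assume that the point is some $w(\sigma,r)$.
First move $r^b$ linearly to $R_\sigma(r^b) \in V'$; by (a), the $b$--part does not change.
Next move $\sigma$ down to $\sigma_0$; by (b), it still does not change.
Finally, move $r$ linearly to $r_0$. Then $r^b$ stays in $V'$, so the $b$--part stays in $V$.

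Thus the path component of $p$ in $U$ is a neighborhood of $p$.
So $X$ is locally path connected and, being Hausdorff, locally arcwise connected.
\end{proofof}

\end{document}
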